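\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Non-vanishing of central values of degree $6$ and $8$ $L$-series]{Non-vanishing of a positive proportion of central values of degree $6$ and degree $8$ $L$-series}
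\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the central value of the degree $6$ $L$-series $L(s,f\times\Ad(g))$ is non-zero for a positive proportion of the level one eigenforms $f$, ordered by weight, when $g$ is any fixed non-dihedral newform. It is also non-zero for a positive proportion of the level one eigenforms $g$ when $f$ is any fixed newform of root number $-1$. We obtain the same result for triple product $L$-series with two fixed factors. The proofs are unconditional and $2$-adic, and no moment of $L$-values is computed.
\end{abstract}

\maketitle

\section{Introduction}

In a natural family of self-dual $L$-series, the central value is expected to vanish only rarely, unless the functional equation forces it to. In degree at most $4$ one can often prove that a positive proportion of the central values is non-zero. In this paper we prove this for families of degree $6$ and $8$. Our starting point is the formula of Pal and de Vera-Piquero \cite{PdVP}, extending one of Ichino \cite{Ichino}, which expresses the central value of a degree $6$ $L$-series as the square of a period of a Saito--Kurokawa lift (see also \cite{Chen,Xue}). Such a formula reduces non-vanishing to a question about modular forms, and this is the question that we address.

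To fix the setting, let $f$ be a holomorphic newform with trivial nebentypus, and let $g,h$ be holomorphic newforms whose nebentypus characters are inverse to each other. We consider the $L$-series $L(s,f\times\Ad(g))$ for $\GL_2\times\GL_3$ and the triple product $L(s,f\times g\times h)$, both normalized to have centre $s=1/2$. If $\bar g$ is the newform with the complex conjugate Fourier coefficients, then
\begin{equation}\label{factorization}
L(s,f\times g\times\bar g)=L(s,f)\,L(s,f\times\Ad(g)).
\end{equation}
Write $\mathcal F_k$ for the set of normalized Hecke eigenforms in $S_k(\SL_2(\Z))$, so that $\sum_{k\le K}\#\mathcal F_k\sim K^2/48$. We say that a property holds for a \emph{positive proportion of the level one eigenforms} if there is $c>0$ such that, for all large $K$, it holds for at least $cK^2$ eigenforms of weight at most $K$.

The usual way to obtain a positive proportion is to compare mollified first and second moments. This has been done in degree $2$ by Iwaniec--Sarnak \cite{IS}, for symmetric squares most recently by Balkanova--Frolenkov \cite{BF}, and for Rankin--Selberg convolutions in \cite{KMV,WW}. Our families have size $K^2$ and conductors of size $K^6$, $K^4$ and $K^8$, and the required second moments are not available. First moments and upper bounds for these and closely related families have been studied by Luo--Sarnak \cite{LS}, Li \cite{Li}, Blomer--Jana--Nelson \cite{BJN} and Huang \cite{Huang1,Huang2}, among others. The non-vanishing results that they yield fall short of a positive proportion. In degree $2$ there are also recent algebraic approaches. Takloo-Bighash \cite{TB} uses Rankin--Cohen brackets to produce any fixed number of non-zero values in large weight. Jin \cite{Jin} proves that $L(1/2,f)\neq0$ for all $f\in\mathcal F_k$ with $4\mid k$, by reducing forms of half-integral weight modulo a prime above $2$. We know of no earlier positive proportion result for any of the three families below.

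\begin{theorem}\label{thm:six}
\begin{itemize}
\item[i)] Let $g$ be a non-dihedral newform of any weight, level and nebentypus. Then $L(1/2,f\times\Ad(g))\neq0$ for a positive proportion of the level one eigenforms $f$.
\item[ii)] Let $f$ be a newform of any level, with trivial nebentypus and root number $-1$. Then $L(1/2,f\times\Ad(g))\neq0$ for a positive proportion of the level one eigenforms $g$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:eight}
Let $g,h$ be non-dihedral newforms of any weights and levels, with mutually inverse nebentypus characters. Then $L(1/2,f\times g\times h)\neq0$ for a positive proportion of the level one eigenforms $f$.
\end{theorem}

\begin{rem}
The hypothesis on $f$ in Theorem \ref{thm:six} ii) is necessary: for $g$ of level one and large weight, the root number of $L(s,f\times\Ad(g))$ is minus that of $f$.
\end{rem}

\begin{rem}
We prove a finer statement (Theorem \ref{thm:main}). In each of the three cases there are a class modulo $4$ and a constant $C$ with the following property. For every $r\geq1$, each interval $[K,2K)$ contains at most $Cr$ weights of this class in which at most $r$ central values are non-zero. On the other hand, we do not compute the proportion, we do not show that it equals $1$, and we do not treat families in which two of the forms vary together.
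\end{rem}

By modularity, Theorem \ref{thm:six} has the following consequence.

\begin{corollary}
Let $E/\Q$ be an elliptic curve. If $E$ has no complex multiplication, then $L(1/2,f\times\operatorname{Sym}^2E)\ne0$ for a positive proportion of the level one eigenforms $f$. If $E$ has root number $-1$, then $L(1/2,E\times\Ad(g))\neq0$ for a positive proportion of the level one eigenforms $g$.
\end{corollary}

Let us describe the strategy. In each case there are Rankin--Cohen brackets $B$ of fixed forms such that every level one eigenform occurring in $B$ has non-zero central value. We therefore need a lower bound for the rank of the matrix $(a_1(T_mT_{m'}B))_{m,m'}$. The brackets vary $2$-adically with the weight, so an $r\times r$ minor of this matrix is an analytic function of the weight. A weight at which the rank is small behaves like a zero of order about $r$. By the Schwarz lemma, it is then enough to find \emph{one} weight at which some $r\times r$ minor has valuation $O(r^2)$.

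We find this weight among forms of level $8$ and quadratic character. There the slopes of $U_2$ in weight $k$ are $1,2,\dots,k-2$, and the eigenforms of slope $n$ form an analytic family. If a bracket has a non-zero component of slope $n_0$, then this component keeps the same size in all $2$-adically close weights $k$. The Atkin--Lehner involution exchanges the slopes $n_0$ and $k-1-n_0$. As $k$ varies, a single non-zero value thus gives lower bounds on a positive proportion of \emph{all} the families, and these produce the minor.

Several ingredients are due to others. The slopes at level $8$ were determined by Buzzard--Kilford \cite{BK}. We reprove their result by a computation in the same spirit, because we need bounds for the projectors. The Atkin--Lehner symmetry of slopes is a key tool of Liu--Wan--Xiao \cite{LWX}. Moving between components of the $2$-adic eigencurve through Atkin--Lehner twins is the idea by which Newton--Thorne \cite{NT} propagate automorphy. The interpolation of brackets is an elementary version of the construction of triple product $p$-adic $L$-functions, as in \cite{AI}. Our use of minors is modelled on the interpolation determinants of transcendence theory. What we add is a quantitative propagation of non-vanishing between the families, and its transfer to level one.

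\subsection{Outline of the paper}
Section \ref{sec:MF} recalls Rankin--Cohen brackets and isolates the properties that we need, under the name of admissible systems. Section \ref{sec:AF} constructs two such systems and relates them to central values. Section \ref{sec:families} interpolates the brackets. The main theorems are proved in Section \ref{sec:main}, subject to the existence of a large minor, which is established in Sections \ref{sec:slopes} and \ref{sec:minor}.

\subsection{Notation and conventions}
We fix a field isomorphism $\C\simeq\C_2$. The symbols $v$ and $|\cdot|=2^{-v(\cdot)}$ always denote the $2$-adic valuation and absolute value, with $v(2)=1$, and $\OO$ is the ring of integers of $\C_2$. For $\phi=\sum a_m(\phi)q^m$ we put $\|\phi\|=\sup_m|a_m(\phi)|$ and $U\phi=\sum a_{2m}(\phi)q^m$. The Fourier coefficients of a modular form of integral or half-integral weight on a congruence subgroup are bounded for $|\cdot|$.

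Characters of $\Z_2^\times$ are extended by zero to $\Q_2$. In particular the trivial character $\one$ is the characteristic function of $\Z_2^\times$. We write $\chi=\left(\frac{2}{\cdot}\right)$ for the even character of conductor $8$, and fix an even character $\epsilon$ of conductor $16$. Thus $\epsilon^2=\bar\epsilon^2=\chi$. We put $x^{\underline i}=x(x-1)\cdots(x-i+1)$ and $W=\left(\begin{smallmatrix}0&-1\\8&0\end{smallmatrix}\right)$. The letter $C$ and all implied constants depend only on the fixed forms, and may change from line to line.

\section{Modular forms and Rankin--Cohen brackets}\label{sec:MF}

Fix $k_1,k_2\in\frac12\Z_{>0}$ whose sum $k_0$ is an even integer. Whenever $\nu$ is given, we write
\[
k=k_0+2\nu.
\]

\subsection{Kernels and their brackets}
By a \emph{kernel} we mean a finite sum
\[
F(\tau_1,\tau_2)=\sum_i g_i(\tau_1)h_i(\tau_2)=\sum_{a,b\in\Q_{\geq0}}F(a,b)e^{2\pi i(a\tau_1+b\tau_2)},
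\]
where $g_i,h_i$ are holomorphic modular forms of weights $k_1,k_2$ on congruence subgroups. The group $\GL_2^+(\Q)$ acts on kernels by
\[
(F|\gamma)(\tau_1,\tau_2)=(\det\gamma)^{k_0/2}(c\tau_1+d)^{-k_1}(c\tau_2+d)^{-k_2}F(\gamma\tau_1,\gamma\tau_2),
\]
the same branch being used in both factors. For an integer $\nu\geq0$ put
\[
P_\nu(a,b)=\binom{k-2}{\nu}^{-1}\sum_{j=0}^\nu(-1)^j\binom{\nu+k_1-1}{j}\binom{\nu+k_2-1}{\nu-j}a^{\nu-j}b^j.
\]
Writing $-b=a-(a+b)$ and using Vandermonde's identity, we get
\begin{equation}\label{Pnu}
P_\nu(a,b)=\sum_{i=0}^\nu c_i(\nu)(a+b)^ia^{\nu-i},\qquad
c_i(\nu)=(-1)^i\binom{\nu+k_1-1}{i}\frac{\nu^{\underline i}}{(2\nu+k_0-2)^{\underline i}}.
\end{equation}
The \emph{Rankin--Cohen bracket} $[F]_\nu=\sum F(a,b)P_\nu(a,b)q^{a+b}$ is a modular form of weight $k$, and a cusp form if $\nu\geq1$. It satisfies $[F|\gamma]_\nu=[F]_\nu|_k\gamma$, where the slash operator includes the factor $(\det\gamma)^{k/2}$ (see \cite[\S7]{Cohen}).

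We say that $F$ has level $2^t$ and character $\psi$ if $F|\gamma=\psi(d)F$ for all $\gamma\in\Gamma_0(2^t)$. Then $F(a,b)=0$ unless $a+b\in\Z$. For such $F$ and a finite order character $\xi$ of $\Z_2^\times$, define kernels by
\[
(\xi F)(a,b)=\xi(a)F(a,b),\qquad (U_\Delta F)(a,b)=F(2a,2b)1_{a+b\in\Z},\qquad (V_\Delta F)(a,b)=F(a/2,b/2).
\]
Here $U_\Delta F$ and $V_\Delta F$ are linear combinations of translates $F|\gamma$, and they affect the level as the usual operators $U$ and $V$ do. In particular, $U_\Delta$ lowers the level $2^t$ to $2^{t-1}$ if $t\geq2$ and $\psi$ is defined modulo $2^{t-1}$.

The kernel $\xi F$ has $2$-power level and character $\psi\xi^2$. Indeed, in adelic terms $F\mapsto\xi F$ is an average of unipotent elements at the prime $2$, acting on the first variable. It commutes with the action of the odd places and of the upper unipotent subgroup, and the diagonal torus multiplies $a$ by a square, exactly as for the twist of a modular form.

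We call $F$ \emph{depleted} if $\one F=F$. Setting $\uu=2^{-\nu}U$, the homogeneity of $P_\nu$ gives
\begin{equation}\label{UV}
[U_\Delta F]_\nu=\uu[F]_\nu,\qquad \uu[V_\Delta F]_\nu=[F]_\nu.
\end{equation}

\begin{lemma}\label{lemma:seed}
If $F$ has $2$-power level and $F(a,b)\neq0$ for some $a>0$, then $[F]_\nu\neq0$ for some $\nu\geq1$.
\end{lemma}
\begin{proof}
For some $m\geq1$, the finitely supported measure $\sum_aF(a,m-a)\delta_a$ on $[0,m]$ is non-zero. The $P_\nu(a,m-a)$ are the Jacobi polynomials for the measure $a^{k_1-1}(m-a)^{k_2-1}da$. If the first measure annihilated them for all $\nu\geq1$, it would be a multiple of the second, which has no atoms.
\end{proof}

\subsection{Admissible systems}
An \emph{admissible system} $\VV$ is a collection of vector spaces $\VV_\eta$, indexed by the finite order characters $\eta$ of $\Z_2^\times$. We require that $\VV_\eta$ consist of kernels of $2$-power level and character $\eta^2$, and that the following hold.
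\begin{itemize}
\item[(A1)] $\xi\VV_\eta\subseteq\VV_{\xi\eta}$ for all $\xi$ and $\eta$.
\item[(A2)] $U_\Delta$ and $V_\Delta$ preserve each $\VV_\eta$.
\item[(A3)] If $F\in\VV_\epsilon$ has level $8$, then $F|W\in\VV_{\bar\epsilon}$.
\item[(A4)] There is a depleted $F\in\VV_\epsilon$ such that $U_\Delta^jF\neq0$ for all $j\geq0$.
\end{itemize}

We say that an element of $\mathcal F_k$ \emph{occurs} in $\phi\in S_k(\Gamma_0(2^t))$ if $\phi$ has a non-zero component in the corresponding eigenspace of the Hecke operators $T_\ell$ with $\ell$ odd. For $\nu\geq1$, let $\mathcal N_k(\VV)\subseteq\mathcal F_k$ be the set of eigenforms that occur in $[F]_\nu$ for some $F\in\VV_\one$.

The next lemma reduces arbitrary kernels to depleted ones.

\begin{lemma}\label{lemma:deplete}
Let $\VV$ be admissible and $F\in\VV_\eta$. There are a monic polynomial $Q$, an integer $j\geq0$ and depleted kernels $H_1,\dots,H_d\in\VV_\eta$ such that
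\[
Q(\uu)[F]_\nu=\sum_{i=1}^d\uu^{i+j}[H_i]_\nu\qquad\text{for all }\nu.
\]
\end{lemma}
\begin{proof}
Choose $j$ so that $H=V_\Delta^jF$ is supported on $a\in\Z_2$. Then $[F]_\nu=\uu^j[H]_\nu$. For kernels with this support property put $\mathbf UH=U_\Delta(H-\one H)$, which has the same property. By \eqref{UV} we have $\uu[H]_\nu=[\mathbf UH]_\nu+\uu[\one H]_\nu$, and hence
\begin{equation}\label{iterate}
\uu^l[H]_\nu=[\mathbf U^lH]_\nu+\sum_{i=1}^{l}\uu^{i}[\one\mathbf U^{l-i}H]_\nu.
\end{equation}
The exponents $a,b$ of $H$ lie in $L^{-1}\Z$ for some odd $L$. So $H(L\tau_1,L\tau_2)$ belongs to $M_{k_1}(\Gamma_1(L'))\otimes M_{k_2}(\Gamma_1(L'))$ for some $L'$ divisible by $8$. After this rescaling $\mathbf U$ becomes $U\otimes U$, which preserves that finite-dimensional space (see \cite[Proposition 1.5]{Shimura} for half-integral weight). Thus $Q(\mathbf U)H=0$ for some monic $Q$, and the corresponding linear combination of the identities \eqref{iterate} proves the lemma.
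\end{proof}

\section{Automorphic forms and periods}\label{sec:AF}

We write $\pi_f$ for the unitary cuspidal representation of $\GL_2(\A)$ attached to a newform $f$. Adelically, a Rankin--Cohen bracket is a linear combination of products of raised vectors. Its Petersson product with a cusp form is therefore a trilinear period of the corresponding automorphic representations.

\subsection{Triple products}

\begin{proposition}\label{prop:triple}
Let $g,h$ be as in Theorem \ref{thm:eight}, of weights $k_1,k_2$. There is an admissible system $\VV$ such that $L(1/2,f\times g\times h)\neq0$ for all $f\in\mathcal N_k(\VV)$.
\end{proposition}
\begin{proof}
The hypothesis on the characters shows that $k_0$ is even, and that the centre acts trivially on $\pi_g\otimes\pi_h$. Let $\Sigma$ be the space of vectors in $\pi_g\otimes\pi_h$ that have lowest weight $(k_1,k_2)$ at infinity and are fixed by the diagonal $\GL_2(\Z_\ell)$ for every odd $\ell$. Write $\Sigma=\Sigma'\otimes\pi_{g,2}\otimes\pi_{h,2}$. Two infinite-dimensional irreducible representations of $\GL_2(\Q_\ell)$ with the same central character have a $\GL_2(\Z_\ell)$-type in common \cite{Casselman}. Applying this to $\pi_{g,\ell}^\vee$ and $\pi_{h,\ell}$ at the ramified primes, we see that $\Sigma'\neq0$.

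Restricting $\Phi\in\Sigma$ to $\GL_2^+(\R)^2$ gives a kernel $F_\Phi$, and we claim that $\Phi\mapsto F_\Phi$ is injective. Suppose that a vector $\phi\in\pi_g$, fixed by a compact open subgroup $J$, vanishes on $\GL_2^+(\R)$. By strong approximation $\sum_\xi(\xi\circ\det)\phi=0$, where $\xi$ runs over the finite order Hecke characters that are trivial on $\det J$. The representations $\pi_g\otimes\xi$ are distinct because $g$ is not dihedral, so $\phi=0$. The same holds for $h$, and the claim follows.

Let $\Sigma_\eta\subset\Sigma$ be the subspace on which the diagonal action of $\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$, for $y\in\Z_2^\times$ and $x\in\Z_2$, is by $\eta(y)$. Put $\VV_\eta=\{F_\Phi:\Phi\in\Sigma_\eta\}$. We have $F_\Phi|\gamma=F_{\gamma^{-1}\Phi}$, with $\gamma^{-1}$ acting at the finite places, so these kernels have $2$-power level and character $\eta^2$.

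View $\pi_{g,2}\otimes\pi_{h,2}$ as a space of functions of $(a,b)\in(\Q_2^\times)^2$ through the Kirillov models. Up to non-zero constants, the operators $\xi$, $U_\Delta$ and $V_\Delta$ act on these functions by the formulas of Section \ref{sec:MF}, with $1_{a+b\in\Z_2}$ in place of $1_{a+b\in\Z}$. This gives (A1) and (A2). If $F_\Phi$ has level $8$, then by injectivity $\Phi$ is fixed by $\left(\begin{smallmatrix}1&0\\8\Z_2&1\end{smallmatrix}\right)$. Since $W$ conjugates $\diag(y,1)$ to $\diag(y^{-1},1)$ modulo the centre, (A3) follows. For (A4), take a non-zero vector of $\Sigma'$ and the Kirillov function $\epsilon(a)\one(b)$. This function is not killed by any power of $U_\Delta$, so by injectivity neither is the kernel.

Finally let $\Phi\in\Sigma_\one$. The adelic bracket of $\Phi$ is fixed by $\diag(\hat\Z^\times,1)$, so it is the adelization of $[F_\Phi]_\nu$. If $f$ occurs in it, then the trilinear period on $\pi_f\otimes\pi_g\otimes\pi_h$ is not identically zero. By the theorem of Harris--Kudla \cite{HK}, this implies $L(1/2,f\times g\times h)\neq0$.
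\end{proof}

\subsection{The $\SL_2$-period}
Here we use the period on which \cite{PdVP} is based. Let $\pi$ and $\sigma$ be cuspidal representations of $\mathrm{PGL}_2(\A)$ and $\GL_2(\A)$, let $\psi'$ be a non-trivial character of $\A/\Q$, and let $\tilde\pi$ belong to the Waldspurger packet $\mathrm{Wald}_{\psi'}(\pi)$. If $\mathbf h\in\tilde\pi$, $\mathbf g\in\sigma$, and $\Theta$ is a theta function of the Weil representation $\omega_{\psi'}$, then
\begin{equation}\label{Qiu}
\int_{\SL_2(\Q)\backslash\SL_2(\A)}\overline{\mathbf h}\,\mathbf g\,\Theta\neq0\quad\Longrightarrow\quad L(1/2,\pi\times\Ad(\sigma))\neq0.
\end{equation}
See \cite[Proposition 4.1]{Qiu} and \cite[Theorem 7.1]{GG}, as recalled in \cite[\S6.1]{PdVP}.

\begin{proposition}\label{prop:jacobi}
Let $f$ be a newform of weight $2w$, level $N$, trivial nebentypus and root number $-1$. There is an admissible system $\VV$ such that $L(1/2,f\times\Ad(g))\neq0$ for all $g\in\mathcal N_k(\VV)$.
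\end{proposition}
\begin{proof}
By Skoruppa--Zagier \cite{SZ}, there is a Jacobi cusp form $\sum c(n,r)q^n\zeta^r$ of weight $w+1$ and index $N$, a newform with the same Hecke eigenvalues as $f$. Let $h_\mu$, for $\mu\in\Z/2N\Z$, be the coefficients of its theta decomposition \cite[\S5]{EZ}. They have weight $k_2=w+1/2$. Choose $\delta\in\{0,1\}$ with $\delta\equiv w+1\pmod 2$, and put $\theta_\mu=\sum_{r\equiv\mu\,(2N)}r^\delta q^{r^2/4N}$, of weight $k_1=\delta+1/2$. Then $k_0$ is even, the kernel $F_0=\sum_\mu\theta_\mu(\tau_1)h_\mu(\tau_2)$ has level $1$, and
\[
F_0(r^2/4N,\,n-r^2/4N)=2r^\delta c(n,r)\qquad(r>0).
\]
Let $\psi$ be the standard character of $\A/\Q$. The $\theta_\mu$ come from $\omega_{\psi^N}$. By the Hecke equivariance of the Skoruppa--Zagier lift, the $h_\mu$ generate a sum of members of $\mathrm{Wald}_{\psi^{-N}}(\pi_f)$ (cf.\ \cite[Chapter 7]{BS}).

Let $\mathcal S$ be the space of kernels spanned by the products of an $\SL_2(\Q)$-translate of some $\theta_\mu$ with an $\SL_2(\Q)$-translate of some $h_{\mu'}$. Let $\VV_\eta$ consist of the kernels of $2$-power level and character $\eta^2$ in $\sum_{\gamma\in\GL_2^+(\Q)}\mathcal S|\gamma$. Properties (A2) and (A3) are clear. Property (A1) holds because each $\mathcal S|\gamma$ is stable under rational translations of $\tau_1$.

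For (A4) take $F=\epsilon V_\Delta^{v(4N)}F_0$. It suffices to find, for each $j$, an odd $r>0$ and an $n$ divisible by $2^j$ with $c(n,r)\neq0$. Since $f$ has root number $-1$, there is by \cite{FH} a fundamental discriminant $D<0$ such that all primes dividing $2N$ split in $\Q(\sqrt D)$ and $L(1/2,f\otimes\chi_D)\neq0$. Choose $r>0$ with $r^2\equiv D\pmod{2^{j+2}N}$, and put $n=(r^2-D)/4N$. By \cite[II.4, Corollary 1]{GKZ}, $c(n,r)\overline{c(n,r)}$ is a non-zero multiple of $L(1/2,f\otimes\chi_D)$, so $c(n,r)\neq0$.

If $g\in\mathcal N_k(\VV)$, then some $[F']_\nu$ with $F'\in\mathcal S$ is not orthogonal to some $\GL_2^+(\Q)$-translate of $g$. The complex conjugate of this Petersson product is a sum of integrals as in \eqref{Qiu}, with $\psi'=\psi^{-N}$, $\pi=\pi_f$ and $\sigma=\pi_g$. Hence $L(1/2,f\times\Ad(g))\neq0$.
\end{proof}

\section{$2$-adic families of brackets}\label{sec:families}

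\subsection{The weight region}
Fix an integer $\nu_0$, of which only the parity matters in this section. For a continuous character $\kappa:\Z_2^\times\to\C_2^\times$ put $\nu(\kappa)=\log\kappa(5)/\log5$. Using the coordinate $\kappa(5)-1$, define
\[
\Omega=\{\kappa:\ \kappa(-1)=(-1)^{\nu_0},\ \ v(\kappa(5)-1)\geq1/3,\ \ v(2\nu(\kappa)-1)\leq1/2\}.
\]
This is a closed disc with finitely many open discs removed, and the function $\nu$ is bounded on it.

For $|\nu|\le\sqrt2$, let $\kappa_\nu$ be the character with $\kappa_\nu(-1)=(-1)^{\nu_0}$ and $\kappa_\nu(5)=5^\nu$. Both $\kappa_\nu$ and $\kappa_\nu\epsilon$ lie in $\Omega$, and the function $\nu(\cdot)$ takes the value $\nu$ at both. We call $\nu$ \emph{classical} if it is a positive integer congruent to $\nu_0$ modulo $2$. In that case $\kappa_\nu(x)=x^\nu$.

\subsection{Interpolation}
Put $\Pi(\nu)=(\nu+1)\cdots(\nu+k_0/2-1)$, and consider the rational functions $\tilde c_i=\Pi c_i$, for all $i\geq0$, with $c_i$ as in \eqref{Pnu}. The factors $2\nu+m$ with $m$ even in the denominator of $c_i$ are the $2(\nu+k_0/2-1-l)$ with $0\leq l<i/2$. Up to a power of $2$, they cancel against
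\[
\Pi(\nu)\,\nu^{\underline i}=(\nu+k_0/2-1)^{\underline{i+k_0/2-1}}.
\]
The factors $2\nu+m$ with $m$ odd have valuation at most $1/2$ on $\Omega$. Hence $\tilde c_i$ is analytic on $\Omega$, and $|\tilde c_i|\leq2^{C_0(i+1)}$ there for some constant $C_0$.

For a depleted kernel $H$ and an integer $s\geq C_0+1$, define
\[
\BB_H^s(\kappa)=\sum_{m\geq1}q^m\sum_{a+b=2^sm}H(a,b)\,\kappa(a)\sum_{i\geq0}\tilde c_i(\nu(\kappa))\Big(\frac{2^sm}{a}\Big)^i.
\]

\begin{proposition}\label{prop:family}
The coefficients of $\BB_H^s$ are analytic and uniformly bounded on $\Omega$, and $U\BB_H^s=\BB_H^{s+1}$. If $\nu$ is classical and $\xi\in\{\one,\epsilon\}$, then
\begin{equation}\label{specialization}
\BB_H^s(\kappa_\nu\xi)=\Pi(\nu)\,U^s[\xi H]_\nu+T,\qquad\text{where }\|U^jT\|\leq C\,2^{-(j+1)(k-1)}\text{ for all }j\geq0.
\end{equation}
\end{proposition}
\begin{proof}
The first assertions follow from the bound for $\tilde c_i$, since every $a$ that appears is a unit. Let $\nu$ be classical. By \eqref{Pnu}, the terms with $i\leq\nu$ give $\Pi(\nu)U^s[\xi H]_\nu$. For $\nu<i\leq k-2$, the numerator of $c_i$ vanishes at $\nu$ and its denominator does not. The terms with $i\geq k-1$ contribute at most $C|2m|^{k-1}$ to the $m$-th coefficient.
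\end{proof}

Suppose now that $H$ has character $\chi$, so that $\epsilon H$ has trivial character. We fix $s_0=s_0(H)\geq C_0+1$ so large that, for all $\nu\geq1$,
\[
U^{s_0}[H]_\nu\in S_k(8,\chi)\qquad\text{and}\qquad U^{s_0}[\epsilon H]_\nu\in S_k(\Gamma_0(2)).
\]
For $s\geq s_0$, let $G_H^s(\kappa)$ be the infinite matrix, indexed by $m,m'\geq1$, with entries
\[
G_H^s(\kappa)_{m,m'}=\sum_{\substack{d\mid(m,m')\\ d\text{ odd}}}\chi(d)\kappa(d)^2d^{k_0-1}\,a_{mm'/d^2}(\BB_H^s(\kappa)).
\]
For classical $\nu$, this is the usual formula for $a_1(T_mT_{m'}\,\cdot\,)$ in weight $k$, with $T_2=U$. The character is $\chi$ at $\kappa=\kappa_\nu$, and it is trivial at $\kappa=\kappa_\nu\epsilon$.

\subsection{Two estimates for analytic functions}

\begin{lemma}\label{lemma:schwarz}
Let $\phi$ be analytic and bounded by $1$ on $|x|\leq\sqrt2$, and suppose that $\sup_{|x|\leq1}|\phi(x)|\geq2^{-B}$.
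\begin{itemize}
\item[i)] There is $x\in\Z_2$ with $v(\phi(x))\leq3B$.
\item[ii)] For an integer $K\geq1$, put $v_{x,K}(\phi)=\min\{v(\phi(x')):v(x'-x)\geq K\}$. Then the sum of $v_{x,K}(\phi)$ over the integers $K\leq x<2K$ is at most $5BK$.
\end{itemize}
\end{lemma}
\begin{proof}
The $i$-th Taylor coefficient of $\phi$ has valuation at least $i/2$. By Weierstrass preparation,
\[
v(\phi(x))=b+\sum_{i=1}^Zv(x-x_i)\qquad(|x|\leq1),
\]
with $0\leq b\leq B$, $Z\leq2B$ and $x_i\in\OO$. The $x\in\Z_2$ with $v(x-x_i)>j$ lie in a single class modulo $2^{j+1}$. So the mean of $v(x-x_i)$ over $\Z_2$ is at most $1$, which gives i). For ii), note that $v_{x,K}(\phi)=b+\sum_i\min(K,v(x-x_i))$, and that
\[
\sum_{K\le x<2K}\min(K,v(x-x_i))\leq\sum_{j=0}^{K-1}\Big(\frac{K}{2^{j+1}}+1\Big)\leq2K.\qedhere
\]
\end{proof}

The second estimate is a form of Harnack's inequality.

\begin{lemma}\label{lemma:harnack}
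There is a constant $C$ such that every non-zero analytic function $\phi$ on $\Omega$ with $|\phi|\leq1$ satisfies
\[
\min_{|\nu|\leq1}v(\phi(\kappa_\nu\epsilon))\leq C\min_{|\nu|\leq1}v(\phi(\kappa_\nu)).
\]
\end{lemma}
\begin{proof}
We work on the Berkovich line \cite{BR}. The two minima are the values of $u=v(\phi)\geq0$ at the Gauss points $\zeta',\zeta$ of two discs in $\Omega$. Let $\Gamma$ be the finite tree spanned by $\zeta$, $\zeta'$, the Gauss point of the outer disc, and the boundary points of the removed discs. Every point on the path from $\zeta$ to $\zeta'$ corresponds to a disc that lies in $v(\kappa(5)-1)\geq1/2$ and contains a point with $\nu=0$. So $|2\nu-1|\geq1$ along this path, and the path meets no boundary point of $\Omega$.

At a point of $\Gamma$ that is not a boundary point, the outgoing slopes of $u$ sum to zero. Each direction leaving $\Gamma$ leads into a disc contained in $\Omega$, so its slope is non-negative. Hence $u$ is concave on the edges of $\Gamma$, and at each vertex $x$ of the path its outgoing slopes along $\Gamma$ have non-positive sum.

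Let $\lambda$ be the minimal length of an edge. Since $u\geq0$ is concave on edges, each of these slopes is at least $-u(x)/\lambda$. Each is therefore at most $\deg(x)u(x)/\lambda$. By concavity again, $u(x')\leq Cu(x)$ for every vertex $x'$ adjacent to $x$. The lemma follows by moving along the path.
\end{proof}

\section{The main result}\label{sec:main}

The following proposition is proved in Section \ref{sec:minor}.

\begin{proposition}\label{prop:minor}
Let $\VV$ be an admissible system. There are an integer $\nu_0$, finitely many depleted kernels $H_1,\dots,H_d\in\VV_{\bar\epsilon}$, an integer $s\geq2+\max_is_0(H_i)$ and a constant $C$ with the following property. For every $r\geq1$ there are an index $i$, an $r\times r$ minor $\Delta$ of $G_{H_i}^s$, and a classical $\nu_1$ such that
\[
v(\Delta(\kappa_{\nu_1}))\leq Cr^2.
\]
\end{proposition}

\begin{theorem}\label{thm:main}
Let $\VV$ be an admissible system. There are an integer $\nu_0$ and a constant $C$ such that, for all integers $r,K\geq1$,
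\[
\#\{\nu\equiv\nu_0\!\!\pmod 2:\ K\leq\nu<2K,\ \ \#\mathcal N_{k_0+2\nu}(\VV)\leq r\}\leq Cr.
\]
\end{theorem}
\begin{proof}
Take the data of Proposition \ref{prop:minor}. After multiplying the $H_i$ by a power of $2$, we may assume that the $\BB_{H_i}^{s-2}$ are bounded by $1$ on $\Omega$, and that \eqref{specialization} holds for them with $C=1$. This changes the valuation of an $r\times r$ minor by $O(r)$.

Let $H=H_i$ and $\Delta$ be given by the proposition for the size $4r$. Then $|\Delta|\leq1$ on $\Omega$. By Lemma \ref{lemma:harnack}, the function $\phi(\nu)=\Delta(\kappa_\nu\epsilon)$ satisfies the hypotheses of Lemma \ref{lemma:schwarz} with $B=O(r^2)$.

Let $\nu$ belong to the set that we want to count, and put
\[
\varphi=\Pi(\nu)U^{s-2}[\epsilon H]_\nu\in S_k(\Gamma_0(2)),\qquad \varphi'=(U^2-2^{k-2})\varphi.
\]
By \eqref{specialization} we have $\|\varphi\|\leq1$ and $\BB_H^s(\kappa_\nu\epsilon)\equiv\varphi'\pmod{2^{k-2}}$. On newforms of level $2$ we have $U^2=2^{k-2}$, and $\epsilon H\in\VV_\one$ by (A1). So $\varphi'$ lies in the span of the forms $f(\tau)$ and $f(2\tau)$ with $f\in\mathcal N_k(\VV)$. This span is stable under all $T_m$ and has dimension at most $2r$. Hence the integral matrix $G'=(a_1(T_mT_{m'}\varphi'))$ has rank at most $2r$.

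Since $k-2\geq K$, we have $G_H^s(\kappa_\nu\epsilon)\equiv G'\pmod{2^K}$. The entries of $G_H^s(\kappa_{\nu'}\epsilon)$ are power series in $\nu'$ with coefficients in $\OO$. The same congruence therefore holds at every $\nu'$ with $v(\nu'-\nu)\geq K$. Expand the $4r\times4r$ minor $\Delta(\kappa_{\nu'}\epsilon)$ multilinearly in its rows. In each non-zero term at least $2r$ rows are divisible by $2^K$, so
\[
v_{\nu,K}(\phi)\geq2rK.
\]
By Lemma \ref{lemma:schwarz} ii), the number of such $\nu$ is at most $5B/2r=O(r)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:six} and \ref{thm:eight}]
Let $K$ be large and take $r=\lfloor K/4C\rfloor$ in Theorem \ref{thm:main}. Then $\#\mathcal N_k(\VV)>r$ for at least $K/4-1$ weights $k\leq k_0+4K$. So $\bigcup_k\mathcal N_k(\VV)$ contains a positive proportion of the level one eigenforms. Theorem \ref{thm:eight} now follows from Proposition \ref{prop:triple}, and Theorem \ref{thm:six} ii) from Proposition \ref{prop:jacobi}. For Theorem \ref{thm:six} i), apply Theorem \ref{thm:eight} with $h=\bar g$. Both factors on the right of \eqref{factorization} are entire, so both are non-zero at $1/2$ whenever their product is.
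\end{proof}

\section{Computation of slopes at level $8$}\label{sec:slopes}

\subsection{Explicit forms}
With $\eta$ now denoting Dedekind's function, put
\begin{gather*}
z=\frac{\eta(2\tau)^2\eta(8\tau)^4}{\eta(\tau)^4\eta(4\tau)^2}=q+4q^2+12q^3+\cdots,\qquad
A=\frac{\eta(\tau)^8}{\eta(2\tau)^4}=\Big(\sum_{n\in\Z}(-1)^nq^{n^2}\Big)^4,\\
E=1-2\sum_{n\geq1}\sum_{d\mid n}\chi(d)d\,q^n\in M_2(8,\chi),\qquad y=z(1+4z),\qquad Y=y(2\tau).
\end{gather*}
The function $z$ is a Hauptmodul for $X_0(8)$. It has its zero at $\infty$ and its pole at the cusp $0$, and it takes the values $-1/4$ and $-1/8$ at the other two cusps. The function $y=\eta(4\tau)^8/\eta(\tau)^8$ is a Hauptmodul for $X_0(4)$. The form $A\in M_2(\Gamma_0(8))$ lies in $1+8q\Z[[q]]$, and its only zero is a double zero at the cusp $0$. Comparing divisors and first Fourier coefficients, one finds
\begin{equation}\label{identities}
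Y=\frac{z^2}{1+8z},\qquad A(2\tau)=(1+8z)A,\qquad E^2=(1+4z)(1+8z)A^2.
\end{equation}

By the first identity, $z(\tau)$ and $z(\tau+1/2)$ are the two roots of $Z^2-8YZ-Y$. Hence $Uz=4y$. With $x=\sqrt{1+8z}$, the same identity gives $1+8z(2\tau)=(1+x^2)/2x$ and $1+4z(2\tau)=(1+x)^2/4x$. The other two identities then yield
\begin{equation}\label{catalan}
\frac{E(\tau)}{E(2\tau)}=\frac{2}{1+x}=c(2z),\qquad\text{where }c(X)\in\Z[[X]]\text{ satisfies }c=1-Xc^2.
\end{equation}

For $|\nu|\leq\sqrt2$ put $E_k=EA^{k/2-1}\in1+q\OO[[q]]$. Its coefficients are analytic in $\nu$. If $\nu\geq1$ is an integer, then $E_k$ vanishes to order $k-1$ at the cusp $0$, to order $1/2$ at the cusps where $z=-1/4$ or $z=-1/8$, and nowhere else. It follows that
\begin{equation}\label{basis}
S_k(8,\chi)=E_k\cdot\langle z,z^2,\dots,z^{k-2}\rangle.
\end{equation}
Since $\chi$ is primitive, this space has a basis of newforms.

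\subsection{The operator $U$}
For $\phi=E_k\sum_{m\geq1}b_mz^m$ and $R\in2^\Q$ with $R\geq1$, put $\|\phi\|_R=\sup_m|b_m|R^m$. Then $\|\phi\|_1=\|\phi\|$. Let $\mathcal B_\nu$ be the Banach space with orthonormal basis $E_k(2z)^m$, $m\geq1$. Its norm is $\|\cdot\|_2$.

\begin{proposition}\label{prop:slopes}
Let $|\nu|\leq1$.
\begin{itemize}
\item[i)] If $1\leq R\leq2$, then $\|U\phi\|_{R^2}\leq\|\phi\|_R$.
\item[ii)] The non-zero eigenvalues of $U$ on $\mathcal B_\nu$ are simple, and can be labelled $\alpha_1,\alpha_2,\dots$ with $v(\alpha_n)=n$. The Riesz projector $e_n$ of $\alpha_n$ has norm at most $1$, and its matrix entries are analytic in $\nu$. If $e_{\leq n}=e_1+\cdots+e_n$, then on $\mathcal B_\nu$
\[
\|U^j(1-e_{\leq n})\|\leq2^{-j(n+1/2)}\quad(j\geq0),\qquad\|U^{-1}e_{\leq n}\|\leq2^{n+1/2}.
\]
\item[iii)] If $\nu\geq1$ is an integer, then $S_k(8,\chi)$ is the image of $e_{\leq k-2}$.
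\end{itemize}
\end{proposition}
\begin{proof}
By \eqref{identities} and \eqref{catalan}, we have $U(E_k\psi)=E_kU(\mu\psi)$, where
\[
\mu=E_k(\tau)/E_k(2\tau)=c(2z)(1+8z)^{1-k/2}\in\OO[[2z]],\qquad\mu\equiv c(2z)\pmod{2\OO[[2z]]}.
\]
Choose $\varpi$ with $|\varpi|=1/R$. As $\varpi^2Y=(\varpi z)^2/(1+8z)$, the ring $\OO[[\varpi z]]$ is free over $\OO[[\varpi^2Y]]$ with basis $1,\varpi z$. Moreover
\begin{equation}\label{Uformula}
U\big(\psi_0(\varpi^2Y)+\varpi z\,\psi_1(\varpi^2Y)\big)=\psi_0(\varpi^2y)+4\varpi y\,\psi_1(\varpi^2y).
\end{equation}
The right hand side lies in $\OO[[\varpi^2z]]$, because $\varpi^2y=\varpi^2z(1+4z)$ and $v(\varpi)\leq1$. This proves i).

Now take $\varpi=2$, and put $X=2z$ and $Z=4z$. By i) we can write $U(\mu X^j)=\sum_{i\geq1}N_{ij}Z^i$ with $N_{ij}\in\OO$ analytic in $\nu$. The matrix of $U$ on $\mathcal B_\nu$ is then $(2^iN_{ij})$.

We compute $N$ modulo $2$. We have $4Y\equiv X^2$. By \eqref{Uformula}, $U$ therefore kills the odd powers of $X$ modulo $2$, and sends $X^{2i}$ to $t^i$, where $t=4y=Z+Z^2$. By \eqref{catalan}, $c(X)\equiv1+Xc(X^2)$. Also $tc(t)\equiv Z$, because both sides have no constant term and solve $\lambda^2+\lambda\equiv t$. Hence
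\[
U(\mu X^{2i})\equiv t^i,\qquad U(\mu X^{2i+1})\equiv t^{i+1}c(t)\equiv Zt^i.
\]
So $U(\mu X^j)$ is congruent to a monic polynomial of degree $j$ in $Z$. In other words, $N$ is unitriangular modulo $2$.

It follows that the $i$-th coefficient of $P(T)=\det(1-TU)$ has valuation exactly $i(i+1)/2$, since the leading principal minor dominates all the others. This gives the statement on the eigenvalues. The same argument applies to the leading block of size $k-2$, and with \eqref{basis} it proves iii).

For the projectors we use Serre's theory \cite[\S\S6--7]{Serre}. The matrix entries of the $i$-th coefficient of the Fredholm resolvent $P(T)(1-TU)^{-1}$ are sums of products of $i$ entries of $U$ taken from distinct rows. They thus have valuation at least $i(i+1)/2$. On the circle $|T|=2^{n+1/2}$, the term of degree $n$ strictly dominates in $P(T)$, uniformly in $\nu$. So on this circle $(1-TU)^{-1}$ is a Laurent series of norm at most $1$, whose coefficients have entries analytic in $\nu$. This series is
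\[
\sum_{j\geq0}T^jU^j(1-e_{\leq n})-\sum_{j\geq1}T^{-j}U^{-j}e_{\leq n},
\]
and the remaining assertions of ii) follow.
\end{proof}

For an integer $\nu\geq1$ and $1\leq n\leq k-2$, let $f_n\in S_k(8,\chi)$ be the normalized newform with $U$-eigenvalue $\alpha_n$. These newforms are not too congruent to each other.

\begin{corollary}\label{cor:separate}
Let $1\le i\leq r'\leq k-2$. There are numbers $t_i(m)$, almost all zero, such that $|t_i(m)|\leq2^{r'+1}$ and $\sum_mt_i(m)a_m(f_n)=\delta_{in}$ for all $n\leq r'$.
\end{corollary}
\begin{proof}
Let $\phi=\sum_{n\leq r'}x_nf_n$. By Proposition \ref{prop:slopes}, $\|\phi\|_4\leq\|U^{-1}\phi\|_2\leq2^{r'+1}\|\phi\|_2$. Since $\|\phi\|_2^2\leq\|\phi\|_1\|\phi\|_4$, we get $\|\phi\|_2\leq2^{r'+1}\|\phi\|_1$. Therefore, using \eqref{basis} for the last equality,
\[
|x_n|=|a_1(e_n\phi)|\leq\|\phi\|_2\leq2^{r'+1}\|\phi\|_1=2^{r'+1}\max_{m\leq k}|a_m(\phi)|.
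\]
So all elementary divisors of the matrix $(a_m(f_n))_{m\le k,\,n\le r'}$ divide $2^{r'+1}$, which proves the claim.
\end{proof}

\section{Computation of a large minor}\label{sec:minor}

For $\phi\in S_k(2^t,\chi)$ and $n\leq k-2$, put $\ell_n(\phi)=\alpha_n^{-j}a_1(e_nU^j\phi)$, where $j$ is so large that $U^j\phi$ has level $8$. This does not depend on $j$, and $\ell_n(U\phi)=\alpha_n\ell_n(\phi)$. If $\phi$ has level $8$, then $\ell_n(\phi)$ is the coefficient of $f_n$ in $\phi$.

\subsection{The components of the family}
Let $H$ be a depleted kernel of character $\chi$, and put $s_1=s_0(H)+7$.

\begin{proposition}\label{prop:components}
For $s\geq s_1$, the series $\BB_H^s(\kappa_\nu)$ lies in $\mathcal B_\nu$ for all $|\nu|\leq1$, and the function
\[
\LL_{H,n}^s(\nu)=a_1(e_n\BB_H^s(\kappa_\nu))
\]
is analytic on this disc. It satisfies $|\LL_{H,n}^s|\leq C\,2^{-n(s-s_1)}$. If $\nu$ is classical and $n\leq k-2$, then
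\begin{equation}\label{interpolation}
\LL_{H,n}^s(\nu)=\Pi(\nu)\,\alpha_n^s\,\ell_n([H]_\nu).
\end{equation}
\end{proposition}
\begin{proof}
Write $\BB_H^{s_0}(\kappa_\nu)=E_k\sum_{m\geq1}b_m(\nu)z^m$. The $b_m$ are analytic and uniformly bounded on $|\nu|\leq\sqrt2$. By \eqref{specialization} and \eqref{basis}, $|b_m(\nu)|\leq C2^{-k}$ whenever $\nu$ is classical and $k\leq m$.

For large $m$, choose $J=\lfloor m/20\rfloor$ consecutive classical values of $\nu$ with $m/2\leq k\leq m$. Let $p_m$ be the Newton interpolation polynomial of $b_m$ at these points. The divided difference of order $j$ has denominator $2^jj!$, so $|p_m|\leq C2^{-m/2+5J/2}\leq C2^{-3m/8}$ on $|\nu|\leq\sqrt2$. The function $b_m-p_m$ is bounded by $C$ on this disc and has $J$ zeros in $|\nu|\leq1$. It is therefore at most $C2^{-J/2}$ on $|\nu|\leq1$. Altogether $|b_m|\leq C2^{-m/40}$ on $|\nu|\leq1$.

Thus $\|\BB_H^{s_0}(\kappa_\nu)\|_R\leq C$ for $R=2^{1/64}$. Applying Proposition \ref{prop:slopes} i) seven times gives $\|\BB_H^{s_1}(\kappa_\nu)\|_4\leq C$, uniformly for $|\nu|\le1$. The analyticity of $\LL_{H,n}^s$ and its bound now follow from Proposition \ref{prop:slopes} ii), since $\LL_{H,n}^s=\alpha_n^{s-s_1}\LL_{H,n}^{s_1}$.

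For \eqref{interpolation}, we must show that the error $T\in\mathcal B_\nu$ in \eqref{specialization} satisfies $e_{\leq k-2}T=0$. By \eqref{specialization} and Proposition \ref{prop:slopes} ii), both $U^jT$ and $U^j(1-e_{\leq k-2})T$ have norm $\|\cdot\|$ of size $O(2^{-j(k-3/2)})$ as $j\to\infty$. Hence so does $U^je_{\leq k-2}T$. As the eigenvalues $\alpha_1,\dots,\alpha_{k-2}$ have valuation less than $k-3/2$, this forces $e_{\leq k-2}T=0$.
\end{proof}

\subsection{The Atkin--Lehner involution}
By \cite[Theorem 2.1]{AL}, a newform $f\in S_k(8,\chi)$ satisfies $f|W=\lambda\bar f$, with $\lambda=\pm8^{(k-1)/2}a_2(f)^{-3}$ and $a_2(f)a_2(\bar f)=2^{k-1}$. Therefore
\begin{equation}\label{twin}
f_n|W=\lambda f_{k-1-n},\qquad v(\lambda)=3(k-1)/2-3n.
\end{equation}

\begin{proposition}\label{prop:twin}
Let $\VV$ be an admissible system. There are an integer $\nu_0$, depleted kernels $H_1,\dots,H_d\in\VV_{\bar\epsilon}$ and an infinite arithmetic progression $\mathcal P$ of positive integers with the following property. For each $n\in\mathcal P$ there are an index $i$ and a classical $\nu$, with $\nu\leq n\leq k-2$, such that
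\[
v(\ell_n([H_i]_\nu))\leq Cn.
\]
\end{proposition}
\begin{proof}
Take $F$ as in (A4), and choose $t$ so that $F^\flat=U_\Delta^tF\in\VV_\epsilon$ has level $8$. By Lemma \ref{lemma:seed}, there are $\nu_0\geq1$ and $n_0\leq k_0+2\nu_0-2$ with $\ell_{n_0}([F^\flat]_{\nu_0})\neq0$. This fixes $\nu_0$. By \eqref{UV}, also $\ell_{n_0}([F]_{\nu_0})\neq0$.

By \eqref{interpolation}, the analytic function $\LL_{F,n_0}^{s_1}$ does not vanish at $\nu_0$. It thus has constant valuation on $\nu_0+2^e\Z_2$ for some $e\geq1$. For the integers $\nu\geq\nu_0$ in this class, \eqref{interpolation} and \eqref{UV} give
\[
v(\ell_{n_0}([F^\flat]_\nu))\leq C.
\]
Put $F^\sharp=F^\flat|W$, which lies in $\VV_{\bar\epsilon}$ by (A3), and put $n=k-1-n_0$. By \eqref{twin},
\[
v(\ell_n([F^\sharp]_\nu))\leq C\nu.
\]

Now apply Lemma \ref{lemma:deplete} to $F^\sharp$, and then apply $\ell_n$. With $\beta=2^{-\nu}\alpha_n$ we obtain
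\[
Q(\beta)\,\ell_n([F^\sharp]_\nu)=\sum_{i=1}^d\beta^{i+j}\ell_n([H_i]_\nu).
\]
Here $v(\beta)=\nu+k_0-1-n_0$ tends to infinity with $\nu$. So for large $\nu$ we have $v(\beta)>0$, and the lowest non-zero term of $Q$ dominates in $Q(\beta)$. In particular $v(Q(\beta))\leq C\nu$. Hence $v(\ell_n([H_i]_\nu))\leq C\nu$ for some $i$. As $\nu$ runs over the large integers congruent to $\nu_0$ modulo $2^e$, the numbers $n=2\nu+k_0-1-n_0$ form an arithmetic progression, and they satisfy $\nu\leq n\leq k-2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:minor}}
Take the data of Proposition \ref{prop:twin}, and put $s=4+\max_is_1(H_i)$. After multiplying the $H_i$ by a power of $2$, Proposition \ref{prop:components} gives
\begin{equation}\label{decay}
|\LL_{H_i,n}^s(\nu)|\leq2^{-4n}\qquad\text{for all }i,\ n\text{ and }|\nu|\leq1.
\end{equation}

Let $r\geq1$. The first $2dr$ terms of $\mathcal P$ are $O(r)$, and $2r$ of them correspond to the same kernel $H=H_i$. Write $\LL_n=\LL_{H,n}^s$. For each of these $2r$ values of $n$, Proposition \ref{prop:twin} and \eqref{interpolation} give a classical $\nu$, depending on $n$, with $v(\LL_n(\nu))=O(r)$.

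We first pass to a single weight. In the variable $x=(\nu-\nu_0)/2$, each $\LL_n$ is analytic and bounded by $1$ for $|x|\leq2$. The supremum norm on $|x|\leq1$ is multiplicative. So the product of our $2r$ functions satisfies the hypotheses of Lemma \ref{lemma:schwarz} with $B=O(r^2)$. By part i) of that lemma and continuity, there are arbitrarily large classical $\nu_1$ at which this product has valuation $O(r^2)$. For such a $\nu_1$, keep the $r$ factors of smallest valuation. We obtain a set $I$ of $r$ integers with
\[
n\leq C_1r\quad\text{and}\quad v(\LL_n(\nu_1))\leq C_1r\qquad(n\in I),
\]
where $C_1$ is an integer independent of $r$ and $\nu_1$.

Put $r'=(C_1+2)r$ and $k=k_0+2\nu_1$. Choose $\nu_1$ so large that $k-2\geq r'$, and that the error in \eqref{specialization} satisfies $\|T\|\leq2^{-4r'}$. By \eqref{specialization} and \eqref{interpolation},
\[
\BB_H^s(\kappa_{\nu_1})=\sum_{n\leq k-2}\LL_n(\nu_1)f_n+T.
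\]
The Fourier coefficients of the $f_n$ are integral. The Hecke relations and \eqref{decay} therefore give
\[
G_H^s(\kappa_{\nu_1})_{m,m'}\equiv\sum_{n\leq r'}\LL_n(\nu_1)\,a_m(f_n)\,a_{m'}(f_n)\pmod{2^{4r'}}.
\]
With the numbers $t_i(m)$ of Corollary \ref{cor:separate}, we deduce that for $i,j\in I$
\[
\sum_{m,m'}t_i(m)\,t_j(m')\,G_H^s(\kappa_{\nu_1})_{m,m'}\equiv\delta_{ij}\LL_i(\nu_1)\pmod{2^{2r'-2}}.
\]
Since $2r'-2>C_1r$, the determinant of this $r\times r$ matrix has valuation $\sum_{i\in I}v(\LL_i(\nu_1))\leq C_1r^2$. By the Cauchy--Binet formula, it is a finite linear combination of $r\times r$ minors of $G_H^s(\kappa_{\nu_1})$, with coefficients of valuation at least $-2r(r'+1)$. So one of these minors has valuation at most
\[
C_1r^2+2r(r'+1)=O(r^2).
\]
This proves Proposition \ref{prop:minor}, and with it Theorems \ref{thm:six} and \ref{thm:eight}.\qed

\end{document}
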